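\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\SO}[1]{\mathbb{SO}(#1)}
\newcommand{\Or}[1]{\mathbb{O}(#1)}
\newcommand{\SU}[1]{\mathbb{SU}(#1)}
\newcommand{\Un}[1]{\mathbb{U}(#1)}
\newcommand{\Sp}[1]{\mathbb{S}\mathrm{p}(#1)}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\lap}{\lessapprox}
\newcommand{\nS}{\nabla^{\Sigma}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks[3]

\title{Isoperimetric regions of the classical compact groups}
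\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sets of given Haar measure and least perimeter in $\SO N$, $\SU N$ and $\Sp N$ for large $N$, and show that they undergo a phase transition at the measures $\Phi(\pm1)$, where $\Phi$ is the standard normal distribution function. For a fixed measure outside $[\Phi(-1),\Phi(1)]$, every minimizer is a translate of a set that is exactly invariant under conjugation. Inside the interval, every minimizer depends on a single matrix coefficient, and in $\SO N$ it is exactly a spherical cap.
\end{abstract}

\maketitle

\section{Introduction}

Concentration of measure on the classical compact groups is a basic tool in random matrix theory and high-dimensional geometry; see \cite{MeBook} for an account. On the sphere and in Gaussian space, concentration follows from an exact statement: among sets of given measure, caps and half-spaces respectively have the least boundary. On the groups it is instead derived from bounds on the Ricci curvature \cite{GM}, or from logarithmic Sobolev inequalities such as the one E.\ and M.\ Meckes proved in order to study the spectral measures of powers of random matrices \cite{MM}. These inequalities have the right order in the dimension, but they do not say which events are the least concentrated.

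In this paper we answer that question for the simple classical groups of large rank. An \emph{isoperimetric region} is a set of least perimeter, for the bi-invariant metric, among sets of the same measure. Sets which differ by a null set are identified. Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. We show in Theorem \ref{T:main} that if $N$ is large and $E\subseteq\SO N$ is an isoperimetric region whose measure $v$ is bounded away from $0$ and $1$, then
\begin{align}
\min\{v,1-v\}\le\Phi(-1)-\tfrac CN
&\quad\Longrightarrow\quad WE\text{ is conjugation invariant for some }W\in\Or N,\label{E:spectral}\\
\min\{v,1-v\}\ge\Phi(-1)+\tfrac CN
&\quad\Longrightarrow\quad E\text{ is a cap }\{U:\ip{Ua}{b}>s\}.\label{E:cap}
\end{align}
Here $\Phi(-1)=0.1586\dots$. In the range \eqref{E:spectral} the extremal events are spectral: $E$ is close to a set $\{\Tr(WU)>t\}$, with corrections given by traces of powers of $WU$, and caps are not optimal. In the range \eqref{E:cap}, L\'evy's isoperimetric inequality holds on $\SO N$ with no loss at all (Corollary \ref{T:Levy}). Theorem \ref{T:other} gives the same transition, at the same volumes, for $\SU N$ and $\Sp N$. We do not treat the two windows of width $O(1/N)$ around $\Phi(\pm1)$, and in the range \eqref{E:spectral} we do not prove that the minimizer is unique up to isometry.

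Isoperimetric regions are known in few compact manifolds. They are nearly round balls when the volume is sufficiently small \cite{MJ}. Ritor\'e and Ros \cite{RR} found them in $\SO3=\mathbb{RP}^3$, where balls give way to tubes, and Viana \cite{Vi} found them in all real projective spaces. For groups of large rank, the closest earlier work is the theorem of Cacciatori, Shioya, Ursino and Yokota \cite{CSUY} that the rescaled groups converge, as pyramids in Gromov's sense, to infinite-dimensional Gaussian space. The transition is invisible in that limit, where all half-spaces are optimal. Formally, if $\Tr A^TA=1$ and $v=\Phi(-t)$, then the half-space $\{\Tr(A^TU)>s\}$ of measure $v$ has normalized perimeter
\[
\varphi(t)\Big(1+\frac{t^2-1}{4N}\Tr\big[(A^TA)^2\big]+\cdots\Big).
\]
This favors matrices of rank one when $|t|<1$, and multiples of orthogonal matrices when $|t|>1$. The difficulty is to reach an exact conclusion in growing dimension, where minimizers may be singular and the usual regularity estimates degenerate.

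The proof has three parts. After some preliminaries in Section \ref{S:poly}, we construct in Section \ref{S:model} a family of polynomial hypersurfaces whose mean curvature is constant to any order in $1/N$, apart from a linear term. This is a formal Lyapunov--Schmidt reduction, in the spirit of \cite{Ye}. In Section \ref{S:compare} we show that every minimizer is within an arbitrary power of $1/N$ of a member of the family. In Section \ref{S:symmetry} we use the second variation to identify that member, and we use the semisimplicity of its stabilizer to turn approximate symmetry into exact symmetry. These sections treat $\SO N$, and Section \ref{S:other} gives the changes for the other groups. The starting point, that almost minimal sets are close to half-spaces, is proved in the appendix.

\section{Polynomials and hypersurfaces}\label{S:poly}

Until Section \ref{S:other}, $G$ is either component of $\Or N$, so that we may multiply on both sides by arbitrary orthogonal matrices. Its uniform probability measure is $\mu$, with expectation $\E$, and $N$ is large. We write $\ip AB=\Tr A^TB$, and $|\cdot|$ for the Euclidean norm of a matrix or tensor. The Riemannian metric is $(N-1)/2$ times the induced one, and $\Per(E)$ is the total variation of $\ind E$ with respect to $\mu$. Put
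\[
X=\sqrt N\,U,\qquad x_B=\ip BX,\qquad \eps=\frac1{N-1}.
\]
The operators $\nabla$, $\Delta$ and $\Gamma(g,g')=\ip{\nabla g}{\nabla g'}$ are those of $G$, with $\Gamma(g)=\Gamma(g,g)$, while $\partial$ is the Euclidean derivative in $X$. The projection onto the tangent space at $U$ is $B\mapsto\frac12(B-UB^TU)$, which gives
\begin{equation}\label{E:Lap}
\Delta=L_0+\eps L_1,\qquad
L_0=\sum\partial_{ij}^2-\sum X_{ij}\partial_{ij},\qquad
L_1=\sum\partial_{ij}^2-\sum X_{il}X_{kj}\partial_{ij}\partial_{kl}.
\end{equation}
Thus $L_0$ is the Ornstein--Uhlenbeck operator of the standard Gaussian measure $\gamma$. Differentiating along geodesics also gives
\begin{equation}\label{E:derivs}
|\nabla g|\le2|\partial g|,\qquad \norm{\nabla^2g}_{op}\le4|\partial^2g|+4N^{-1/2}|\partial g|.
\end{equation}

The first part of the next proposition follows from $\Ric=\frac{N-2}{2(N-1)}\ge\frac13$; see \cite{BL}. The second follows from the formula for the Casimir eigenvalues; see \cite[Proposition 4.1]{CSUY}.

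\begin{prop}\label{T:standard}
Let $P_s=e^{s\Delta}$.
\begin{enumerate}
\item We have $|\nabla P_su|\le P_s|\nabla u|$, and $\Gamma(\Phi^{-1}(P_su))\le1/(2s)$ if $0\le u\le1$ is nonconstant. Hence $\norm{\nabla P_su}_\infty\le\norm u_\infty/\sqrt{2s}$ and $\norm{\ind E-P_s\ind E}_1\le\sqrt{2s}\Per(E)$. Moreover $\Per(E)\ge3^{-1/2}\varphi(\Phi^{-1}(\mu(E)))$, and $1$-Lipschitz functions are uniformly subgaussian.
\item The first nonzero eigenvalue of $-\Delta$ is $1$. Its eigenfunctions are the $x_B$, and $\norm{x_B}_2=|B|$. The next eigenvalue is $2-o(1)$. Eigenfunctions with eigenvalue at most $d$ are polynomials of degree at most $3d$.
\end{enumerate}
\end{prop}

We need a norm in which $L_1$ is bounded. Write a homogeneous polynomial as $\ip T{X^{\otimes k}}$ with $T$ symmetric, so that $T$ has $k$ row indices and $k$ column indices. A \emph{contraction} of $T$ is obtained by summing over some disjoint pairs of row indices and some disjoint pairs of column indices, possibly none. Let $\norm p_*^2$ be the sum of $|T'|^2$ over all contractions $T'$ of all homogeneous parts of $p$.

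Contracting one tensor against another gives a tensor whose norm is at most the product of their norms. The last term of $L_1$ only exchanges two column indices. Therefore, with constants depending only on the degrees,
\begin{equation}\label{E:norm}
\norm{pp'}_*\le C\norm p_*\norm{p'}_*,\qquad
\norm{L_0p}_*+\norm{L_1p}_*\le C\norm p_*,\qquad
\sum_{i,j}\norm{\partial_{ij}p}_*^2\le C\norm p_*^2 .
\end{equation}
A polynomial depending on $N$ and other parameters is \emph{bounded} if its degree and norm are uniformly bounded, and $p=\bO(\delta)$ means that $p/\delta$ is bounded. If $p$ and $p'$ are bounded, then so is $|\partial^kp|^2$, and $\Gamma(p,p')=\ip{\partial p}{\partial p'}+\bO(\eps)$.

Comparisons like the first two parts of the following lemma appear in \cite{EKLM,CSUY}. The third part is the infinitesimal Stein method of \cite{Me08}.

\begin{lemma}\label{T:poly}
\begin{enumerate}
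\item A bounded polynomial $p$ has bounded moments of every order, and $\E p=\int p\,d\gamma+O(\eps)$.
\item A polynomial function on $G$ of bounded degree and bounded $L^2$ norm is represented by a bounded polynomial.
\item If $|A|=1$ and $g=x_A+\bO(\eps)$, then $g$ is within $O(\eps)$ of a standard normal variable in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Solving from the top degree down gives $p-\int p\,d\gamma=L_0p'$ with $\norm{p'}_*\le C\norm p_*$. Hence $\E p-\int p\,d\gamma=-\eps\,\E L_1p'$. By Wick's formula, the norm $M$ of the functional $\E$ on polynomials of degree at most $d$ therefore satisfies $M\le C+C\eps M$. This and \eqref{E:norm} prove (1).

Every tensor is the sum of one whose nontrivial contractions vanish and of tensors containing an identity matrix in two row indices or two column indices. The latter give polynomials of lower degree on $G$. So we may take a representative $p$ all of whose nontrivial contractions vanish. Its homogeneous parts are then orthogonal in $L^2(\gamma)$, and $\norm p_*^2\le\int p^2d\gamma\le\E p^2+C\eps\norm p_*^2$. This proves (2).

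Finally, $\Gamma(g)=1+\bO(\eps)$ and $\Delta g=-g+\bO(\eps)$. The identity $\E[u'(g)\Gamma(g)+u(g)\Delta g]=0$ gives $|\E[u'(g)-gu(g)]|\le C\eps(\norm u_\infty+\norm{u'}_\infty)$, and Stein's lemma gives (3).
\end{proof}

Let $I(v)$ be the least perimeter of a set of measure $v$, which is attained. The next proposition collects known facts on regularity \cite{Mo}, on cutting off the singular set in the second variation \cite{MR}, and on the profile \cite{Ba}.

\begin{prop}\label{T:GMT}
Let $E$ be an isoperimetric region of measure $v\in(0,1)$. Outside a closed set of codimension at least $8$ in $G$, its boundary is a smooth hypersurface $\Sigma$, with inner normal $\nu$ and constant mean curvature $\kappa=-\dv_\Sigma\nu$. The function $I$ is concave, and $\kappa$ is a supergradient of $I$ at $v$.

Let $\sigma$ be the surface measure, of total mass $I(v)$, and let $\mathcal D=L^\infty(\Sigma)\cap W^{1,2}(\Sigma)$. Each function in $\mathcal D$ is a $W^{1,2}$ limit of functions in $C_c^\infty(\Sigma)$ with the same bound. The function $V=|\mathrm{II}|^2+\Ric(\nu,\nu)$ is integrable, and the form
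\[
Q(u,u')=\int\big(\ip{\nS u}{\nS u'}-Vuu'\big)\,d\sigma
\]
satisfies $Q(u):=Q(u,u)\ge0$ for all $u\in\mathcal D$ with $\int u\,d\sigma=0$. If $Z$ is a Killing field, then $\psi=\ip Z\nu$ lies in $\mathcal D$, $\int\psi\,d\sigma=0$, and $Q(\psi,\cdot)=0$.
\end{prop}

From now on $v_0>0$ is fixed, $E$ is an isoperimetric region of measure $v\in[v_0,1-v_0]$, and $t_v=-\Phi^{-1}(v)$. The coarea formula for $x_A$, Lemma \ref{T:poly} and concavity show that $I$ is uniformly bounded, hence uniformly Lipschitz on compact subintervals of $(0,1)$, and that
\begin{equation}\label{E:upper}
I(v)\le\varphi(t_v)+o(1).
\end{equation}
So $|\kappa|\le C$, and $1/C\le\sigma(\Sigma)\le C$ by Proposition \ref{T:standard}. For a smooth function $u$ on $G$,
\begin{equation}\label{E:LapSigma}
\Delta_\Sigma u=\Delta u-\nabla^2u(\nu,\nu)+\kappa\ip{\nabla u}\nu.
\end{equation}

\begin{lemma}\label{T:sigma}
Bounded polynomials have bounded moments of every order with respect to $\sigma$.
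\end{lemma}

\begin{proof}
Let $M_d$ be the largest $L^2(\sigma)$ norm of a polynomial $p$ of degree at most $d$ with $\norm p_*\le1$. For such $p$ we have $-\Delta p=d\,p+p'-\eps L_1p$, with $p'$ bounded and of degree less than $d$. By \eqref{E:norm}, $|\partial p|$ and $|\partial^2p|$ have $L^2(\sigma)$ norms at most $CM_{d-1}$. Using \eqref{E:derivs} and \eqref{E:LapSigma} in $-\int p\Delta_\Sigma p\,d\sigma=\int|\nS p|^2d\sigma$, we get
\[
dM_d^2\le CM_{d-1}^2+CM_d(M_{d-1}+\eps M_d).
\]
So $M_d$ is bounded, by induction. Apply this to powers of $p$.
\end{proof}

We will often localize as follows. Given a fixed number of bounded polynomials, let $q$ be $1$ plus the sum of $|\partial^kp|^2$ over these polynomials $p$ and all $k\ge0$. Then $q$ is bounded, $|\partial q|+|\partial^2q|\le Cq$, and by Taylor's formula
\begin{equation}\label{E:Taylor}
q(X')\le C(1+|X-X'|)^Cq(X).
\end{equation}
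There is thus a smooth \emph{cutoff} $\zeta:G\to[0,1]$, equal to $1$ on $\{q\le N^{1/8}\}$ and to $0$ on $\{q\ge2N^{1/8}\}$, with $|\nabla\zeta|+\norm{\nabla^2\zeta}_{op}\le C$. By Lemmas \ref{T:poly} and \ref{T:sigma}, the set $\{q\ge N^{1/8}\}$ has $\mu$- and $\sigma$-measure smaller than every power of $N$.

Finally, fix a large integer $K$. Constants may depend on $K$ and $v_0$. A quantity is \emph{negligible} if it is $O(N^{a-bK})$, where $a,b>0$ do not depend on $K$. We write $\approx$ and $\lap$ for equality and inequality up to a negligible error, measured in $L^2(\sigma)$ for functions on $\Sigma$. By H\"older's inequality, if $u\approx0$ and $|u|$ is dominated by a bounded polynomial, then $pu\approx0$ for every bounded $p$. Only finitely many pairs $(a,b)$ occur in the proof, so we may choose $K$ to make all negligible terms smaller than any prescribed power of $N$.

\section{A family of model hypersurfaces}\label{S:model}

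For $|A|=1$ let $\tau_j=\Tr[(A^TA)^j]$, so that $0<\tau_j\le1$.

\begin{prop}\label{T:model}
For $|A|=1$ and $t$ in a bounded interval, there are polynomials $f=x_A-t+\bO(\eps)$ and $V_0=1+\bO(\eps)$, a number $h$, and a matrix $B\perp A$ such that
\begin{equation}\label{E:model}
\Gamma(f)=1+\bO(\eps^K),\qquad -\Delta f=h+x_B+V_0f+\bO(\eps^K).
\end{equation}
Moreover,
\begin{equation}\label{E:B}
B=\eps A\,P(A^TA),\qquad P(s)=(t^2-1)(s-\tau_2)+\eps\widetilde P(s),
\end{equation}
where $h$ and the coefficients of $\widetilde P$ are fixed polynomials in $t$, $\eps$ and the $\tau_j$. Everything depends polynomially on $(A,t)$, and the relations above may be differentiated along great circles in $A$. The function $f$ is unchanged when $A$ and $X$ are multiplied on the left and right by the same orthogonal matrices.
\end{prop}

\begin{proof}
Call a complete contraction of copies of $A$ and $X$, rows with rows and columns with columns, a \emph{diagram} if no two copies of $X$ are contracted together. Let $\mathcal A$ be the space of linear combinations of diagrams whose coefficients are polynomials in $t$ not depending on $N$. Any contraction of copies of $A$ has norm at most $1$. So the elements of $\mathcal A$, and their derivatives in $A$, are bounded polynomials in $X$. They also have the stated invariance.

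The space $\mathcal A$ is closed under products, under taking homogeneous parts in $X$, and under $L_0$ and $L_1$. Indeed, $\sum\partial_{ij}^2$ deletes two copies of $X$ and joins their neighbors, and the last term of $L_1$ exchanges the column neighbors of two copies of $X$. Write $x=x_A$ and $X=Y+xA$. By substitution, each element of $\mathcal A$ is a polynomial in $x$ whose coefficients lie in $\mathcal A$ and depend only on $Y$.

We look for expansions $f=x-t+\sum\eps^kf_k$, $V_0=1+\sum\eps^kr_k$, $h=t+\sum\eps^kh_k$ and $B=\sum\eps^kB_k$, with sums over $1\le k<K$. At order $\eps^k$, \eqref{E:model} reads
\[
2\partial_xf_k=a_k,\qquad -(L_0+1)f_k=h_k+x_{B_k}+(x-t)r_k+b_k,
\]
where $a_k,b_k\in\mathcal A$ are determined by the earlier steps. The first equation is solved by $f_k=g_k(Y)+\frac12\int_t^xa_k$. The second can be solved for $r_k$ provided it holds at $x=t$. This requires $(L_0+1)g_k+h_k+x_{B_k}$ to equal a given function of $Y$ in $\mathcal A$.

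Modulo lower degrees, $L_0+1$ acts in degree $d$ as multiplication by $1-d$. So we can choose $g_k$, with terms of degree at least $2$ only, to remove all terms of degree at least $2$. What remains defines $h_k$ and $B_k\perp A$. A diagram of degree $0$ is a product of $\tau_j$'s, and a diagram of degree $1$ is such a product times some $\ip{A(A^TA)^j}X$. This gives the form of $h$ and $B$.

It remains to compute $B_1$. By \eqref{E:Lap}, $\Gamma(x)=1+\eps(1-S)$, where
\[
S(X)=\ip A{XA^TX}=S(Y)+2x\ip{AA^TA}Y+x^2\tau_2.
\]
So $a_1=S-1$ and $b_1=0$. At $x=t$, the operator $L_0+1$ applied to $\frac12\int_t^xa_1$ gives $\frac12\partial_xS-\frac t2(S-1)$. The quadratic part of this is $-\frac t2S(Y)$ and the linear part is $(1-t^2)\ip{AA^TA}Y$. Hence $g_1=-\frac t2S(Y)$ and $B_1=(t^2-1)(AA^TA-\tau_2A)$.
\end{proof}

\section{Comparison with the model}\label{S:compare}

Put $F=\{f>0\}$ and $D=E\triangle F$. As in the Gaussian stability theory of \cite{BBJ}, we choose the direction $A$ by means of the barycenter $b(E)=\int_EX\,d\mu$, and we measure the error by the deviation of the normal.

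\begin{lemma}\label{T:choice}
We can choose $A$ and $t=t_v+O(\eps)$ so that $\mu(D)=o(1)$ and
\begin{equation}\label{E:orth}
\int(\ind E-\ind F)\,y\,d\mu=0\qquad\text{for $y=1$ and for $y=x_{B'}$ with $B'\perp A$.}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:upper} and Proposition \ref{T:near} in the appendix, $\mu(E\triangle\{x_{A_*}>t_v\})=o(1)$ for some unit matrix $A_*$. By Lemma \ref{T:poly}, orthonormal linear functions are asymptotically independent normal variables. Hence $b(E)=\varphi(t_v)A_*+o(1)$, the component $b(F)^\perp$ of $b(F)$ orthogonal to $A$ is $o(1)$, and $\mu(F)=\Phi(-t)+O(\eps)$, uniformly in $(A,t)$. The continuous map
\[
(A,t)\mapsto\Big(\frac{b(E)-b(F)^\perp}{|b(E)-b(F)^\perp|},\ t+\Phi^{-1}(\mu(F))-\Phi^{-1}(v)\Big)
\]
therefore takes values of the form $(A_*+o(1),t_v+O(\eps))$ on a fixed closed ball around $(A_*,t_v)$. By Brouwer's theorem it has a fixed point, and there \eqref{E:orth} holds.
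\end{proof}

With this choice, define
\[
c=\ip{\nabla f}\nu,\qquad e=\frac12\int|\nu-\nabla f|^2d\sigma,\qquad m=\int_D|f|\,d\mu.
\]
Note that $1-c\approx\frac12|\nu-\nabla f|^2$. If $\Theta$ is Lipschitz with $\Theta(0)=0$ and $y$ is smooth, the divergence theorem on $E$ and on $F$ gives
\begin{equation}\label{E:div}
\int\Theta(f)\,y\,c\,d\sigma
=\int_D\operatorname{sgn}(f)\Big[\Theta'(f)\,y\,\Gamma(f)+\Theta(f)\big(\Gamma(y,f)+y\Delta f\big)\Big]d\mu.
\end{equation}
We write $[u]_\delta$ for the truncation of $u$ to $[-\delta,\delta]$.

\begin{lemma}\label{T:excess}
We have $e\lap(1+o(1))m$. For each fixed $\eta>0$,
\[
\sigma(|f|>\eta)\lap C_\eta(e+m),\qquad \mu(D\cap\{|f|>\eta\})\lap o(1)(e+m).
\]
\end{lemma}

\begin{proof}
Since $\E[\Gamma(f)\ind{|f|<\delta}]=-\E[[f]_\delta\Delta f]$, we have
\begin{equation}\label{E:smallball}
\mu(|f|<\delta)\le C\delta+C\eps^K .
\end{equation}
Take $\delta=\eps^{K/2}$. The coarea formula and the Lipschitz continuity of $I$ give
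\[
I(v)\lap\frac1{2\delta}\E\big[|\nabla f|\ind{|f|<\delta}\big]\approx-\frac1{2\delta}\E\big[[f]_\delta\Delta f\big]\approx-\int_F\Delta f\,d\mu .
\]
On the other hand, $I(v)\approx e+\int c\,d\sigma=e-\int_E\Delta f\,d\mu$. By \eqref{E:model} and \eqref{E:orth}, it follows that $e\lap\int_DV_0|f|\,d\mu\lap(1+o(1))m$.

Next, \eqref{E:div} with $y=1$ and $\Theta(r)=\min\{r^2,1\}$ gives $\int\Theta(f)\,d\sigma\lap e+Cm$. This proves the second claim.

For the third, let $u=\ind D\min\{1,(2|f|/\eta-1)_+\}$. By the second claim, its total variation is $\lap C_\eta(e+m)$. It vanishes outside a set of measure $o(1)$. So the coarea formula and the isoperimetric bound in Proposition \ref{T:standard} show that $\E u$ is at most $o(1)$ times its total variation.
\end{proof}

The main estimate of this section says that $\Sigma$ inherits the second spectral gap of $G$. Recall that $Y=X-x_AA$.

\begin{lemma}\label{T:Poincare}
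If $\chi\in\mathcal D$ and $|\chi|\le1$, then
\[
\int\chi^2d\sigma\lap\frac35\int|\nS\chi|^2d\sigma+C\Big(\int\chi\,d\sigma\Big)^2+C\Big|\int\chi Y\,d\sigma\Big|^2+C(e+m).
\]
\end{lemma}

\begin{proof}
We may assume that $\chi$ is smooth on $G$. Fix a small $\theta>0$. In this proof, $\beta$ denotes any nonnegative quantity that is $\lap C_\theta(e+m)$, and the constants in $O(\theta)$ do not depend on $\theta$.

\emph{Coordinates.} Let $q$ and $\zeta$ be associated with the bounded polynomials $(f-x_A+t)/\eps$, $(\Gamma(f)-1)/\eps$ and $(\Delta f+f+t)/\eps$. On $\{q\le N^{1/4}\}$, by \eqref{E:derivs}, the field $\nabla f/\Gamma(f)$ has covariant derivative $O(N^{-1/2})$ in operator norm and divergence $-(t+f)+O(N^{-1/2})$.

Let $\ell=\log N$ and $\Sigma_0=\{f=0,\ q<N^{1/6}\}$, with surface measure $\sigma_0$. By \eqref{E:Taylor}, the flow of this field identifies $\Sigma_0\times(-\ell,\ell)$ with an open set $\mathcal C\subseteq\{q\le N^{1/4}\}$ that contains $\{|f|<\ell,\ q\le2N^{1/8}\}$. Write $(\pi,r)$ for the coordinates, so that $r=f$. Up to factors $1+o(1)$, the metric on $\mathcal C$ is the product metric and
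\[
d\mu=\frac{\varphi(t+r)}{\varphi(t)}\,d\sigma_0\,dr.
\]
A perimeter measure is determined by the volume measure and the norm on covectors. Hence on $\{|r|<\theta\}$, the measure $\sigma$ is within a factor $1+O(\theta)$ of the surface measure of $\Sigma$ in the Riemannian product, whatever the dimension.

\emph{Most of $\Sigma$ is a graph.} Call a point of $\Sigma$ \emph{tilted} if $|\nu-\nabla f|>\theta$ there, and call $\{z\}\times(-\theta,\theta)$ a \emph{segment}. Let $\Sigma'$ consist of the untilted points of $\Sigma\cap\mathcal C$ with $|r|<\theta/2$ that are the only point of $\Sigma$ on their segment. On $\pi(\Sigma')$, the image of $\sigma|_{\Sigma'}$ has density $1+O(\theta)$ with respect to $\sigma_0$. We claim that
\begin{equation}\label{E:graph}
\sigma(\Sigma\setminus\Sigma')+\sigma_0(\Sigma_0\setminus\pi(\Sigma'))\le\beta .
\end{equation}
The tilted points, the points with $|f|\ge\theta/2$, and the points outside $\mathcal C$ have $\sigma$-measure at most $\beta$, by Lemma \ref{T:excess}. Almost every segment misses the singular set and meets $\Sigma$ transversally in finitely many points, with alternating signs of $c$. If there are at least two such points, then the untilted ones are at most twice as many as the tilted ones. The area formula now bounds the first term in \eqref{E:graph}, and with it the measure of the segments that meet $\Sigma\setminus\Sigma'$. A segment that misses $\Sigma$ has half its length in $D$, so these segments have measure at most $Cm/\theta^2$. This proves \eqref{E:graph}.

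\emph{Extension of $\chi$.} Let $\alpha=\alpha(r)\in[0,1]$ be smooth, equal to $1$ for $|r|\le\theta/2$, and supported in $|r|<\theta$. For $z\in\Sigma_0$ put
\[
w_0(z)=-\int\ind E(z,r)\,\partial_r(\alpha\chi)\,dr,\qquad w=[w_0]_1 .
\]
Then $w\circ\pi=\chi$ on $\Sigma'$. If $T$ is a compactly supported vector field on $\Sigma_0$, then in the Riemannian product the field $\partial_r(\alpha\chi)T-T(\alpha\chi)\partial_r$ has divergence $\partial_r(\alpha\chi)\dv T$. Its normal component on $\Sigma$ is the derivative of $\alpha\chi$ along a tangent vector of $\Sigma$ of length at most $|T|$. By the divergence theorem, the variation measures satisfy
\[
|Dw|\le|Dw_0|\le(1+O(\theta))\,\pi_*\big(|\nS(\alpha\chi)|\,\sigma\big).
\]

Let $W$ be the product of $w\circ\pi$, $\zeta$, and a cutoff in $r$ that equals $1$ for $|r|\le\ell/4$ and $0$ for $|r|\ge\ell/2$. Extend $W$ by zero to $G$. The two cutoffs differ from $1$ only on a set of negligible measure, since $x_A$ is subgaussian. Separating $\Sigma'$ from its complement and using \eqref{E:graph}, we find that $|DW|\le a\mu+\varrho$ for a function $a$ and a measure $\varrho$, with
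\begin{equation}\label{E:W}
\begin{gathered}
\varphi(t)\,\E W^2=(1+O(\theta))\int\chi^2d\sigma+O(\beta),\qquad
\varphi(t)\,\E a^2\le(1+O(\theta))\int|\nS\chi|^2d\sigma,\\
\varrho(G)\le\beta^{1/2}\norm{\nS\chi}_{L^2(\sigma)}+\beta .
\end{gathered}
\end{equation}

\emph{The spectral gap.} Let $\mathcal E(s)=-\E[W\Delta P_sW]$, so that $\mathcal E(s)\ge\norm{\nabla P_sW}_2^2$. Since $|W|\le1$, integration by parts and Proposition \ref{T:standard} give $\mathcal E(s)\le\norm a_2\mathcal E(s)^{1/2}+\varrho(G)/\sqrt{2s}$. Hence $\mathcal E(s)\le\E a^2+2\varrho(G)/\sqrt{2s}$. Integrate over $0<s<1/100$. If $\Pi$ is the projection onto the affine functions, the result is
\begin{equation}\label{E:gap}
1.9\,\E(W-\Pi W)^2\le\E a^2+C\varrho(G).
\end{equation}

\emph{The affine part.} Since $x_A=t+r+\bO(\eps)$ and $\int(t+r)\varphi(t+r)\,dr=0$, we have $|\E Wx_A|\lap o(1)\norm W_2$. Now let $y=1$, or $y=x_{B'}$ with $B'\perp A$ and $|B'|=1$. Then $\partial_ry=\Gamma(y,f)/\Gamma(f)$ is $O(\eps)$ in $L^2(\mathcal C,\mu)$. The one-dimensional Gaussian Hardy inequality gives, for $|r'|\le1$,
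\[
\int_{-\ell}^\ell|y(z,r)-y(z,r')|^2\varphi(t+r)\,dr\le C\int_{-\ell}^\ell|\partial_ry|^2\varphi(t+r)\,dr.
\]
So over $\pi(\Sigma')$ we may replace $y$ by its value on $\Sigma'$, with an error $o(1)$ in $L^2$. Using \eqref{E:graph}, Cauchy--Schwarz, and the bounds for $y$ in $L^2(\mu)$ and $L^2(\sigma)$, we obtain
\[
\varphi(t)\,\E Wy=\int\chi y\,d\sigma+O(\theta)\norm\chi_{L^2(\sigma)}+O(\beta^{1/2}).
\]
This bounds $\E(\Pi W)^2$. Since $1/1.9<3/5$, combining it with \eqref{E:W} and \eqref{E:gap} and taking $\theta$ small proves the lemma.
\end{proof}

\begin{prop}\label{T:close}
Both $e$ and $m$ are negligible. On $\Sigma$ we have $\nu\approx\nabla f$ and $f\approx0$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$ and let $\chi=[f]_\eta$. The constants $C$ below do not depend on $\eta$. Let $y$ be as in \eqref{E:orth}, with $\norm y_2=1$. Then $|\int\chi y(1-c)\,d\sigma|\lap C\eta\sqrt e$ by Lemma \ref{T:sigma}.

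Now apply \eqref{E:div} with $\Theta(r)=[r]_\eta$. By \eqref{E:orth}, the term containing $\Theta'$ is $\lap\mu(D\cap\{|f|>\eta\})^{1/2}$ in absolute value. The remaining term is at most $C\sqrt{\eta m}$, because $\chi^2\le\eta|f|$. By Lemma \ref{T:excess}, therefore, $(\int\chi y\,d\sigma)^2\lap C\eta(e+m)$. Since $|\nS\chi|^2\le\Gamma(f)-c^2$, Lemma \ref{T:Poincare} for $\chi/\eta$ gives
\begin{equation}\label{E:height}
\int\chi^2d\sigma\lap\frac35\int(1-c^2)\,d\sigma+C\eta(e+m).
\end{equation}

Next let $\Theta(r)=r^2/2$ for $|r|\le\eta$, let $\Theta(r)=-1$ for $|r|\ge2\eta$, and interpolate linearly in between. Take $y=1$ in \eqref{E:div}, and recall that $\Delta f=-t-f+\bO(\eps)$. Outside a set of negligible measure, the integrand on the right is at least $(1-C\eta)|f|$ where $|f|\le\eta$, and at least $|f|-C_\eta$ elsewhere. On the left, $-1\le\Theta(f)\le\chi^2/2$. With $c_-=\max\{-c,0\}$, Lemma \ref{T:excess} and \eqref{E:height} give
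\[
m\lap\int\Big(\frac3{10}(1-c^2)+c_-\Big)d\sigma+C\eta(e+m).
\]
For every real $c$ the integrand is at most $\frac35(1-c)$. So $m\lap\frac35e+C\eta(e+m)$, whereas $e\lap(1+o(1))m$. For small $\eta$ this makes $e$ and $m$ negligible. Then \eqref{E:height} and Lemma \ref{T:sigma} give $f\approx0$.
\end{proof}

\section{Exact symmetry}\label{S:symmetry}

We now assume that $||t_v|-1|\ge C_1/N$. By \eqref{E:B} and Lemma \ref{T:choice}, we can choose $C_1$ so that
\begin{equation}\label{E:monotone}
P'\text{ has the sign of }t_v^2-1\text{ and }|P'|\ge\eps\text{ on }[0,1].
\end{equation}
In this section all integrals and $L^p$ norms are taken with respect to $\sigma$. Let $A_k$ be the diagonal matrix whose first $k$ diagonal entries are $k^{-1/2}$ and whose other entries are $0$.

We record two consequences of \eqref{E:LapSigma} and Proposition \ref{T:close}. First, we have the identity $\nabla^2p(\nabla f,\nabla f)=\Gamma(f,\Gamma(f,p))-\frac12\Gamma(p,\Gamma(f))$. So for bounded $p$,
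\begin{equation}\label{E:restrict}
\Delta_\Sigma f\approx\kappa-h-x_B,\qquad\text{and}\qquad \Delta_\Sigma p\approx\Delta p\quad\text{if }\Gamma(f,p)=\bO(\eps^K).
\end{equation}
Second, for a unit matrix $B'\perp A$ we have $\Delta_\Sigma x_{B'}=-x_{B'}+o(1)$ and $|\nS x_{B'}|^2=1+o(1)$ in $L^2$. Integrating by parts,
\begin{equation}\label{E:cov}
\int x_{B'}=o(1),\qquad\int x_{B'}^2=\sigma(\Sigma)+o(1).
\end{equation}

\begin{lemma}\label{T:partial}
After multiplication on both sides by orthogonal matrices, $A\approx A_k$ for some $k$.
\end{lemma}

\begin{proof}
Let $g=\kappa-h-x_B$. By \eqref{E:restrict}, $\int g^2\approx-\int\ip{\nS g}{\nS f}\approx0$. So $B\approx0$ by \eqref{E:cov}.

Let $a_1\ge a_2\ge\cdots$ be the singular values of $A$. Since $B\perp A$, we have $\sum a_i^2P(a_i^2)=0$, and so $P$ has a root $s_0\in[0,1]$. By \eqref{E:B} and \eqref{E:monotone}, every $a_i|a_i^2-s_0|$ is negligible. As $a_1\ge N^{-1/2}$, it follows that $s_0\approx a_1^2$, and that each $a_i$ is negligibly close to $0$ or to $a_1$.
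\end{proof}

A negligible change of $A$ preserves the relations $\nu\approx\nabla f$ and $f\approx0$. So from now on we take $A=A_k$. Then $B$ is both parallel and orthogonal to $A$, whence $B=0$ and $P(1/k)=0$. Lemma \ref{T:Poincare}, applied with the original $A$, remains available with $X$ in place of $Y$ and without its last term.

Let $A'$ be a unit matrix of one of two types:
\begin{itemize}
\item[(i)] symmetric, traceless, and supported in the upper left $k\times k$ block;
\item[(ii)] supported in the lower right $(N-k)\times(N-k)$ block.
\end{itemize}
Let $\dot f=x_{A'}+\bO(\eps)$ be the derivative of $f$ along the great circle from $A_k$ toward $A'$. All the $\tau_j$ are stationary in this direction. By \eqref{E:B}, the derivative of $B$ is $\lambda A'$, where
\[
\lambda=\tfrac{2\eps}kP'(1/k)\ \text{ in case (i)},\qquad \lambda=\eps P(0)\ \text{ in case (ii)}.
\]
By \eqref{E:monotone}, $|\lambda|\ge N^{-3}$. The sign of $\lambda$ is that of $t_v^2-1$ in case (i), and the opposite in case (ii). Differentiating \eqref{E:model} and using \eqref{E:restrict}, we get
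\begin{equation}\label{E:Jacobi}
(\Delta_\Sigma+V_0)\dot f\approx-\lambda x_{A'},\qquad (\Delta_\Sigma+V_0)Z_jf\approx0 .
\end{equation}
Here $(Z_j)$ is an orthonormal frame of left-invariant vector fields. These are Killing fields, and they map bounded polynomials to bounded polynomials.

To use \eqref{E:Jacobi} we must compare $V_0$ with $V$. We have no pointwise control of the curvature of $\Sigma$, but stability gives the following substitute.

\begin{lemma}\label{T:potential}
There is a negligible $\delta$ such that for all $\chi\in\mathcal D$,
\[
\Big|\int(V-V_0)\chi\Big|\le\delta\big(Q(\chi)_+^{1/2}+\norm\chi_2\big).
\]
\end{lemma}

\begin{proof}
Extend $Q$ to vector-valued functions by summing over components, and write $\bar u$ for the mean of $u$ on $\Sigma$. The unit vector $\hat\nu=(0,(\ip{Z_j}\nu)_j)$ has mean zero and satisfies $Q(\hat\nu,\cdot)=0$. In particular $\int V\hat\nu=0$.

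With $\zeta$ chosen as in the proof of Lemma \ref{T:Poincare}, let $n$ be the unit vector in the direction of $(1-\zeta,(\zeta Z_jf)_j)$. It is smooth on $G$, and $|\nabla n|\le CN$ everywhere. Also $n\approx\hat\nu$, so $\bar n\approx0$, and $\Delta_\Sigma n\approx-V_0n$ by \eqref{E:Jacobi}.

The inequality $Q(n-\bar n)\ge0$ gives $\int V\lap\int|\nS n|^2\le C$. The identity $Q(\hat\nu,n)=0$ gives
\[
\int V\ip{\hat\nu}n=-\int\ip{\hat\nu}{\Delta_\Sigma n}\approx\int|\nS n|^2 .
\]
Since $V\ge0$, it follows that $\int V\approx\int|\nS n|^2$ and $\int V|n-\hat\nu|^2\approx0$. Consequently
\[
Q(n-\bar n)\approx0,\qquad\int V(n-\bar n)\approx0 .
\]

Now let $u=\chi n$ and $T=\int V|\chi|$. Since $|n|=1$, we have $Q(u)=Q(\chi)+\int\chi^2|\nS n|^2$. Therefore
\begin{align*}
Q(u-\bar u)&\le Q(\chi)+CN^2\norm\chi_2^2+C\norm\chi_2T,\\
Q(n-\bar n,u-\bar u)&=-\int\chi\big(\ip n{\Delta_\Sigma n}+V\big)+\Big\langle\bar n,\int Vu\Big\rangle+\Big\langle\bar u,\int V(n-\bar n)\Big\rangle.
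\end{align*}
The Cauchy--Schwarz inequality for $Q$ on functions of mean zero yields
\[
\Big|\int(V-V_0)\chi\Big|\le\delta'\big(Q(\chi)_+^{1/2}+\norm\chi_2+T\big)
\]
with $\delta'$ negligible. Applying this to $|\chi|$ shows that $T\le C(Q(\chi)_+^{1/2}+\norm\chi_2)$, which completes the proof.
\end{proof}

\begin{cor}\label{T:rank}
If $|t_v|<1$ then $k=1$, and if $|t_v|>1$ then $k=N$.
\end{cor}

\begin{proof}
Otherwise there is a direction $A'$ with $\lambda\le-N^{-3}$. By \eqref{E:cov}, the mean $s$ of $\dot f$ is $o(1)$. Apply Lemma \ref{T:potential} to $\dot f$ and $\dot f^2$, and use \eqref{E:Jacobi} and \eqref{E:cov}. This gives
\[
0\le Q(\dot f-s)\le Q(\dot f)+2s\int V\dot f\approx\lambda\int(\dot f-2s)x_{A'}=\lambda\big(\sigma(\Sigma)+o(1)\big),
\]
a contradiction.
\end{proof}

If $k=1$, let $H=\SO{N-1}\times\SO{N-1}$, acting by left and right multiplication. If $k=N$, let $H=\SO N$, acting by conjugation. In both cases $H$ fixes $A_k$, and so it fixes $f$. Give its Lie algebra $\mathfrak h$ the Hilbert--Schmidt inner product. For $\xi\in\mathfrak h$, let $Z_\xi$ be the corresponding Killing field and put $\psi_\xi=\ip{Z_\xi}\nu$.

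We know that $\psi_\xi\approx0$, and we want to show that $\psi_\xi=0$. The danger is that the symmetry could fail only on a part of $\Sigma$ too small for our estimates to see. The next lemma rules this out. Its test function is analogous to the function $|\nabla u|$ used by Sternberg and Zumbrun \cite{SZ}; the gain here comes from the commutators in $\mathfrak h$.

\begin{lemma}\label{T:spread}
If $E$ is not invariant under $H$, then there is $\xi\in\mathfrak h$ with $\norm{\psi_\xi}_2=1$ and $\norm{\psi_\xi}_1\ge N^{-5}$.
\end{lemma}

\begin{proof}
Define $\Psi:\Sigma\to\mathfrak h$ by $\ip\Psi\xi=\psi_\xi$. Since $H$ is connected, $\rho=|\Psi|$ does not vanish identically. Where $\rho>0$, let $\omega=\Psi/\rho$.

If $\xi,\xi'\perp\omega$ at a given point, then $Z_\xi$ and $Z_{\xi'}$ are tangent to $\Sigma$ there. By the symmetry of the second fundamental form, at that point
\[
\rho\big(\ip{Z_\xi\omega}{\xi'}-\ip{Z_{\xi'}\omega}\xi\big)=Z_\xi\psi_{\xi'}-Z_{\xi'}\psi_\xi=\ip{[Z_\xi,Z_{\xi'}]}\nu=\pm\rho\ip{[\xi,\xi']}\omega .
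\]
The maximum of $\ip{[\xi,\xi']}\omega$ over unit vectors $\xi,\xi'\perp\omega$ is $\norm{\operatorname{ad}\omega}_{op}$. This is at least $N^{-1/2}/C$, since the Killing form has size of order $N$ and $\dim\mathfrak h\le CN^2$. As $|Z_\xi|\le C\sqrt N|\xi|$, we conclude that $|\nS\omega|\ge1/(CN)$. Hence
\[
Q(\rho)=Q(\Psi)-\int_{\rho>0}\rho^2|\nS\omega|^2\le-\frac{\norm\rho_2^2}{CN^2}.
\]

On the other hand, $0\le Q(\rho-\bar\rho)\le Q(\rho)+2\bar\rho\int V\rho$, and $\int V\rho\le C\norm\rho_2$ by Lemma \ref{T:potential}. So $\norm\rho_2\le CN^2\norm\rho_1$. Choose $\xi$ in an orthonormal basis of $\mathfrak h$ so as to maximize $\norm{\psi_\xi}_1$, and rescale.
\end{proof}

\begin{thm}\label{T:main}
For each $v_0>0$ there are $C$ and $N_0$ with the following property. Let $N\ge N_0$, and let $E\subseteq\SO N$ be an isoperimetric region of measure $v=\Phi(-t_v)\in[v_0,1-v_0]$.
\begin{enumerate}
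\item If $|t_v|\ge1+C/N$, then there is $W\in\Or N$ such that $WE$ is invariant under conjugation by $\SO N$. Moreover $\mu(E\triangle\{\Tr(WU)>t_v\})\to0$, uniformly as $N\to\infty$.
\item If $|t_v|\le1-C/N$, then $E=\{U:\ip{Ua}b>s\}$ for some unit vectors $a,b\in\mathbb R^N$ and some $s$.
\end{enumerate}
\end{thm}

\begin{proof}
By the divergence theorem,
\[
\int\psi_\xi X=-\xi\cdot b(E),
\]
where the dot denotes the action of $\mathfrak h$ on matrices. Since $\psi_\xi\approx0$ for unit $\xi$, the barycenter $b(E)$ is negligibly close to its average over $H$. That average is a multiple of $A_k$, with coefficient $\varphi(t_v)+o(1)$.

We may therefore multiply $E$ by orthogonal matrices negligibly close to the identity so that $b(E)$ becomes exactly block diagonal if $k=1$, and exactly symmetric if $k=N$. For this, use the top singular vectors in the first case and the polar decomposition in the second. The operation is equivalent to a negligible change of $A$, so all the results above still hold. Now each $\xi\cdot b(E)$ is a multiple of a matrix $A'$, which is of type (ii) if $k=1$ and of type (i) if $k=N$.

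Suppose that $E$ is not $H$-invariant, and let $\psi=\psi_\xi$ be given by Lemma \ref{T:spread}. For $u\in\mathcal D$, the identity $Q(\psi,\psi u^2)=0$ gives
\begin{equation}\label{E:ground}
Q(\psi u)=\int\psi^2|\nS u|^2 .
\end{equation}

We first show that $\psi$ has negligible linear part. Take $\dot f$ for the direction $A'$ of $\xi\cdot b(E)$, and take a cutoff $\zeta$ for $\dot f$. Then $u=\zeta\dot f$ satisfies $|u|+|\nabla u|\le N$. By \eqref{E:ground} and Lemma \ref{T:potential}, $\int(V-V_0)\psi u\approx0$. So \eqref{E:Jacobi} gives
\[
0=Q(\psi,u)\approx-\int\psi(\Delta_\Sigma+V_0)u\approx\lambda\int\psi x_{A'} .
\]
Since $|\lambda|\ge N^{-3}$ and $\int\psi X$ is parallel to $A'$, we obtain
\begin{equation}\label{E:nolinear}
\int\psi=0,\qquad\int\psi X\approx0 .
\end{equation}

Next we truncate $\psi$. Let $J(\Lambda)=\int\big([\psi]_\Lambda^2+2\Lambda(|\psi|-\Lambda)_+\big)$, so that $J'(\Lambda)=2\int(|\psi|-\Lambda)_+$. For $\Lambda\ge1$ we have $N^{-10}/C\le J(\Lambda)\le1$, by Jensen's inequality. Hence $\Lambda J'(\Lambda)\le J(\Lambda)/6$ for some $\Lambda\in[N^{11},N^{77}]$, since otherwise $J$ would grow by a factor $N^{11}$ over that interval. For $\chi=[\psi]_\Lambda$ this gives
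\[
\int\psi\chi\le\frac{11}{10}\int\chi^2,\qquad\int\chi^2\ge\frac{N^{-10}}C .
\]
By \eqref{E:ground}, $Q(\psi\chi)\le\Lambda^2\int|\nS\chi|^2$. Since $Q(\psi,\chi)=0$, Lemma \ref{T:potential} now gives
\[
\int|\nS\chi|^2=\int V\psi\chi\le\int V_0\psi\chi+\delta\Lambda\big(\norm{\nS\chi}_2+1\big).
\]
As $V_0=1+\bO(\eps)$ and $0\le\psi\chi\le\Lambda|\psi|$, it follows that $\int|\nS\chi|^2\le\frac65\int\chi^2$.

Also $\norm{\psi-\chi}_{4/3}\le\Lambda^{-1/2}$. So \eqref{E:nolinear} and Lemma \ref{T:sigma} give $(\int\chi)^2+|\int\chi X|^2\le CN^{-11}$. Lemma \ref{T:Poincare}, applied to $\chi/\Lambda$, then yields
\[
\int\chi^2\le\frac35\cdot\frac65\int\chi^2+CN^{-11},
\]
which is impossible. Thus $E$ is $H$-invariant.

If $k=N$, then $x_{A_N}=\Tr U$, and (1) follows by undoing the multiplications and recalling Lemma \ref{T:choice}. If $k=1$, then $E$ is the preimage of a subset of the sphere under $U\mapsto Ue_1$. Up to scale, this map is a Riemannian submersion with fibers of constant volume. So that subset is an isoperimetric region of the sphere, and hence a cap.
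\end{proof}

The proof also describes the shape of the regions in part (1). When $A=A_N$, every diagram is a monomial in the traces $\Tr U^j$. By Proposition \ref{T:close} and \eqref{E:smallball}, $WE$ therefore agrees, up to a set of measure smaller than any prescribed power of $N$, with the set where a recursively computable polynomial in these traces is positive.

\begin{cor}\label{T:Levy}
Let $N$ be large, let $E\subseteq\SO N$ be a Borel set, and let $E^*$ be a cap of the same measure. Write $E_r$ for the geodesic $r$-neighborhood of $E$. If $\mu(E)\ge\Phi(-1)+C/N$ and $\mu(E^*_r)\le\Phi(1)-C/N$, then $\mu(E_r)\ge\mu(E^*_r)$.
\end{cor}

\begin{proof}
By the coarea formula, the increasing function $u(r)=\mu(E_r)$ satisfies $u'\ge I(u)$ almost everywhere. Neighborhoods of caps are caps, so by Theorem \ref{T:main} equality holds for $E^*$ in the stated range. Now integrate $u'/I(u)$.
\end{proof}

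\section{Other groups}\label{S:other}

Let $G=\SU N$ and $d=2$, or let $G=\Sp N$, the group of $N\times N$ quaternionic unitary matrices, and $d=4$. In these groups, the conjugation invariant sets are exactly those determined by the spectral measure.

\begin{thm}\label{T:other}
For each $v_0>0$ there are $C$ and $N_0$ such that the following holds for $N\ge N_0$ and every isoperimetric region $E\subseteq G$ of measure $v\in[v_0,1-v_0]$.
\begin{enumerate}
\item If $|t_v|\ge1+C/N$, then there is $W\in G$ such that membership of $U$ in $E$ depends only on the spectral measure of $WU$, and $\mu(E\triangle\{\sqrt d\Re\Tr(WU)>t_v\})=o(1)$.
\item If $|t_v|\le1-C/N$, then there are unit vectors $a,b$ such that membership of $U$ in $E$ depends only on $b^*Ua$, and $\mu(E\triangle\{\sqrt{dN}\Re(b^*Ua)>t_v\})=o(1)$.
\end{enumerate}
\end{thm}

\begin{proof}
We go through the places where the group was used. Put $\ip AB=\Re\Tr A^*B$ and $X=\sqrt{dN}\,U$. Multiply the induced metric by $\lambda_1$, where $\lambda_1=(N^2-1)/N$ for $\SU N$ and $\lambda_1=2N+1$ for $\Sp N$, and put $\eps=1/(2\lambda_1)$. The cosets of $\SU N$ in $\Un N$ take the place of the components of $\Or N$. Then $\Ric\ge1/2$, and \eqref{E:derivs} and Propositions \ref{T:standard} and \ref{T:GMT} hold with the same references.

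\emph{The Laplacian.} The tangent projection is $B\mapsto\frac12(B-UB^*U)$, with the direction $iU$ removed for $\SU N$. Hence $\Delta=L_0+\eps L_1$, where
\[
L_1p=-\sum_B\partial^2p(B,XB^*X)+L'p
\]
and $B$ runs over a real orthonormal basis of matrices. For $\Sp N$ we have $L'p=-2\Tr\partial^2p$, and for $\SU N$ we have $L'p=\frac2N(\Tr\partial^2p-\partial^2p(iX,iX))$.

\emph{Contractions.} For $\SU N$, write polynomials in $X$ and $\overline X$, and contract an index of $X$ only with an index of $\overline X$. For $\Sp N$, regard $X$ as a complex $2N\times2N$ matrix and contract indices with the symplectic form, which is a unitary matrix. In both cases Wick's formula involves only these contractions, and the corresponding relations on $G$ lower the degree. The sum in $L_1$ is twice the exchange operator in \eqref{E:Lap}, plus its complex conjugate in the case of $\SU N$. The operator $p\mapsto\partial^2p(iX,iX)$ is a real scalar in each bidegree. So \eqref{E:norm} and Lemmas \ref{T:poly} and \ref{T:sigma} hold with the same proofs, and hence so does the appendix.

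\emph{The model.} Let $\mathcal A$ be spanned by the real parts of diagrams, with coefficients that are real polynomials in $t$ and $1/N$. Its elements of degree $0$ and $1$ have the same form as before, with $A^*$ in place of $A^T$. With $S=\ip A{XA^*X}$, we have $\Gamma(x_A)=1+\eps(\mathrm{const}-S)+\bO(\eps^2)$. The constant does not affect $B_1$. So Proposition \ref{T:model} holds, with $\eps\widetilde P$ replaced by $N^{-1}$ times a fixed real polynomial in $s$, $t$, $1/N$, $N\eps$ and the $\tau_j$. Section \ref{S:compare} is unchanged.

\emph{Symmetry.} In Section \ref{S:symmetry}, matrices of type (i) are now Hermitian. If $k=N$, then $H=G$. If $k=1$, then $H$ is the product of two copies of $\SU{N-1}$ or $\Sp{N-1}$, and its orbits are the level sets of $U_{11}$. The bounds on the Killing form and on the dimension are as before.

The only difference is that $H$ may fix more matrices. If $k=1$, it fixes all complex or quaternionic multiples of $A_1$. We can still make $b(E)$ block diagonal by negligible rotations, which is all that was used. If $k=N$ and $G=\SU N$, then $H$ fixes all complex multiples of $A_N$. Since $b(E)=\varphi(t_v)A_N+o(1)$, a negligible rotation makes $e^{-i\alpha}b(E)$ Hermitian for some $\alpha=o(1)$. Then $\int\psi X\,d\sigma$ is a real multiple of $e^{i\alpha}A'$, with $A'$ of type (i). Because $\ip{e^{i\alpha}A'}{A'}=\cos\alpha\ge1/2$, the conclusion \eqref{E:nolinear} follows as before. The rest of the proof of invariance is unchanged. Finally, for $\SU N$ the matrix $W\in\Un N$ that we obtain can be moved into $\SU N$ by a scalar of argument at most $\pi/N$.
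\end{proof}

The full unitary group is not covered, and its answer must be different. With the metric again scaled to have spectral gap $1$, the set $\{\Re\det U>0\}\subseteq\Un N$ has measure $1/2$ and perimeter $1/\pi$, which is less than $\varphi(0)$. The determinant direction, which is what makes a separate argument necessary for the logarithmic Sobolev inequality in \cite{MM}, thus also changes the extremal sets.

\section*{Appendix: almost minimal sets are close to half-spaces}

We follow the semigroup proof of Bobkov's inequality by Bakry and Ledoux \cite{BL}, and the analysis of its equality cases by Carlen and Kerce \cite{CK}. The Ricci curvature of $G$ is only about half of what that argument needs. The other half is supplied, in probability, by \eqref{E:Lap}. Heat smoothing followed by a comparison of polynomials is also the method of \cite{CSUY}.

\begin{prop}\label{T:near}
Suppose that $E=E_N$ satisfies $\mu(E)\to\Phi(-t)$ and $\limsup\Per(E)\le\varphi(t)$, for some $t\in\mathbb R$. Then there are unit matrices $A=A^{(N)}$ with $\mu(E\triangle\{x_A>t\})\to0$.
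\end{prop}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. Let $u_s=P_s\ind E$ and $h_s=\Phi^{-1}(u_s)$. By Proposition \ref{T:standard}, $\Gamma(h_s)\le1/(2s)$, and so $h_s$ has bounded moments for each fixed $s>0$. Put
\[
\Gamma_2(g)=\tfrac12\Delta\Gamma(g)-\Gamma(g,\Delta g)=|\nabla^2g|^2+\Ric(\nabla g,\nabla g),\qquad R(g)=\Gamma_2(g)-\Gamma(g).
\]
Write $o_P(1)$ for a term that tends to $0$ in probability. We claim that for fixed $s$,
\begin{equation}\label{E:curv}
R(h_s)\ge-o_P(1),\qquad\Gamma(\Gamma(h_s))\le4\Gamma(h_s)R(h_s)+o_P(1).
\end{equation}

With $L_0$ in place of $\Delta$, these inequalities hold exactly for every smooth $g$, since then $R(g)=|\partial^2g|^2$. Let $g=\vartheta(p)$, where $p$ is a bounded polynomial and $\vartheta$ has bounded derivatives. The chain rule expresses both sides through $\vartheta'(p)$, $\vartheta''(p)$, $\Gamma(p)$, $\Gamma_2(p)$, $\Gamma(p,\Gamma(p))$ and $\Gamma(\Gamma(p))$. The last four differ by $\bO(\eps)$ from their versions for $L_0$. So \eqref{E:curv} holds for $g$.

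By Proposition \ref{T:standard} and Lemma \ref{T:poly}, the spectral truncations of $u_s$ are bounded polynomials. They converge to $u_s$ in $W^{2,2}$ uniformly in $N$, since $\norm{\nabla^2g}_2\le\norm{\Delta g}_2$. Both sides of \eqref{E:curv} are functions of $(u_s,\nabla u_s,\nabla^2u_s)$ which are uniformly continuous, independently of $N$, where these quantities and $h_s$ are bounded. This proves the claim.

Let $w=(1+\Gamma(h_s))^{1/2}$. From $\partial_sh_s=\Delta h_s-h_s\Gamma(h_s)$, a direct computation gives
\[
(\Delta-\partial_s)\big[\varphi(h_s)w\big]=\frac{\varphi(h_s)}w\Big(R(h_s)-\frac{\Gamma(\Gamma(h_s))}{4w^2}\Big).
\]
The right side is at least $-\Gamma(h_s)\ge-1/(2s)$, because $\Ric\ge0$. By \eqref{E:curv}, it is also at least $T_s-o_P(1)$, where $T_s=\varphi(h_s)w^{-3}\min\{R(h_s)_+,1\}$. Let $\mathcal B(s)=\E[\varphi(h_s)w]$. Bounded convergence gives, for fixed $0<s_0<s_1$,
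\[
\int_{s_0}^{s_1}\E T_s\,ds\le\mathcal B(s_0)-\mathcal B(s_1)+o(1).
\]
Proposition \ref{T:standard} gives $\mathcal B(s_0)\le\E\varphi(h_{s_0})+\E|\nabla u_{s_0}|\le Cs_0^{1/4}+\Per(E)$. By the spectral gap, $\liminf_N\mathcal B(s_1)$ is at least a quantity tending to $\varphi(t)$ as $s_1\to\infty$. Hence $\int_1^2\E T_s\,ds\to0$. Along a subsequence, there is therefore a fixed $s\in[1,2]$ such that $h=h_s$ satisfies $R(h)=o_P(1)$ and $\Gamma(\Gamma(h))=o_P(1)$.

Let $\vartheta$ be smooth, equal to the identity on $[-M,M]$ and locally constant outside $[-2M,2M]$, with $|\vartheta'|\le1$ and $|\vartheta''|\le C/M$. Then
\[
R(\vartheta(h))=\vartheta'(h)^2R(h)+\vartheta'(h)\vartheta''(h)\Gamma(h,\Gamma(h))+\vartheta''(h)^2\Gamma(h)^2\le CM^{-2}+o_P(1).
\]
The left side is dominated by $C_M(1+|\nabla^2u_s|^2)$. This is uniformly integrable, by the approximation above and the bound $|\nabla^2p|^2\le\Gamma_2(p)$. So $\limsup\E R(\vartheta(h))\le CM^{-2}$.

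Now $\E R(g)=\E[g\,\Delta(\Delta+1)g]$, which by Proposition \ref{T:standard} is at least the squared distance from $g$ to the affine functions. Letting $M\to\infty$ and passing to a subsequence, we find $a\ge0$, $b\in\mathbb R$ and unit matrices $A$ with
\[
u_s=\Phi(ax_A+b)+o(1)\quad\text{in }L^2(\mu).
\]

Expand $\Phi(ax+b)=\sum c_kH_k(x)$ in orthonormal Hermite polynomials. By \eqref{E:Lap}, we have $\Delta H_k(x_A)=-kH_k(x_A)+\bO(\eps)$. So for each integer $j$, the spectral projection of $\ind E$ onto $[0,j+\frac12]$ is $\sum_{k\le j}e^{ks}c_kH_k(x_A)+o(1)$. These projections converge to $\ind E$ uniformly in $N$, because $\norm{\ind E-P_r\ind E}_2^2\le C\sqrt r$. Since $x_A$ is asymptotically normal, it follows that $g=\sum e^{ks}c_kH_k$ converges in $L^2(\gamma)$, that it takes values in $\{0,1\}$, and that $\ind E-g(x_A)\to0$ in probability.

The Ornstein--Uhlenbeck semigroup at time $s$ maps $g$ to $\Phi(ax+b)$, and $a>0$ because $g$ is not constant. So the convolution of the tempered distribution $g'$ with a Gaussian density is a Gaussian density. Taking Fourier transforms, $g'$ is either a Gaussian density or a point mass. Only the second is compatible with $g\in\{0,1\}$. Hence $g=\ind{(t,\infty)}$.
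\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} D.~Bakry and M.~Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, \emph{Invent. Math.} 123 (1996).

\bibitem{BBJ} M.~Barchiesi, A.~Brancolini and V.~Julin, Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality, \emph{Ann. Probab.} 45 (2017).

\bibitem{Ba} V.~Bayle, A differential inequality for the isoperimetric profile, \emph{Int. Math. Res. Not.} (2004).

\bibitem{CSUY} S.~L. Cacciatori, T.~Shioya, P.~Ursino and S.~Yokota, Gaussian pyramid limits of high-dimensional classical groups, arXiv:2612.03419.

\bibitem{CK} E.~A. Carlen and C.~Kerce, On the cases of equality in Bobkov's inequality and Gaussian rearrangement, \emph{Calc. Var. Partial Differential Equations} 13 (2001).

\bibitem{EKLM} D.~Ellis, G.~Kindler, N.~Lifshitz and D.~Minzer, Product mixing in compact Lie groups, ECCC report TR23-133 (2023).

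\bibitem{GM} M.~Gromov and V.~D. Milman, A topological application of the isoperimetric inequality, \emph{Amer. J. Math.} 105 (1983).

\bibitem{Me08} E.~Meckes, Linear functions on the classical matrix groups, \emph{Trans. Amer. Math. Soc.} 360 (2008).

\bibitem{MeBook} E.~Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{MM} E.~Meckes and M.~Meckes, Spectral measures of powers of random matrices, \emph{Electron. Commun. Probab.} 18 (2013).

\bibitem{Mo} F.~Morgan, Regularity of isoperimetric hypersurfaces in Riemannian manifolds, \emph{Trans. Amer. Math. Soc.} 355 (2003).

\bibitem{MJ} F.~Morgan and D.~L. Johnson, Some sharp isoperimetric theorems for Riemannian manifolds, \emph{Indiana Univ. Math. J.} 49 (2000).

\bibitem{MR} F.~Morgan and M.~Ritor\'e, Isoperimetric regions in cones, \emph{Trans. Amer. Math. Soc.} 354 (2002).

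\bibitem{RR} M.~Ritor\'e and A.~Ros, Stable constant mean curvature tori and the isoperimetric problem in three space forms, \emph{Comment. Math. Helv.} 67 (1992).

\bibitem{SZ} P.~Sternberg and K.~Zumbrun, Connectivity of phase boundaries in strictly convex domains, \emph{Arch. Rational Mech. Anal.} 141 (1998).

\bibitem{Vi} C.~Viana, Isoperimetry and volume preserving stability in real projective spaces, arXiv:1907.09445.

\bibitem{Ye} R.~Ye, Foliation by constant mean curvature spheres, \emph{Pacific J. Math.} 147 (1991).

\end{thebibliography}

\end{document}
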